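\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{dichotomy}{Dichotomy Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The Dichotomy Conjecture]{The Dichotomy Conjecture for sets of integers: Sidon sets and sets of analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Dichotomy Conjecture for subsets $E$ of the integers, and of every torsion-free discrete abelian group: either $E$ is a Sidon set, or every function which operates on the restriction algebra $A(E)$ is analytic at the origin. The main point is that on every non-Sidon set, the exponentials $e^{ia}$ of real functions of norm $t$ can have norm exponentially large in $t$. The dichotomy for countable compact subsets of the line follows as well.
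\end{abstract}

\maketitle

\section{Introduction}

The work of Helson, Kahane, Katznelson and Rudin \cite{HKKR} on the converse of the Wiener--L\'evy theorem led to the following conjecture, which has been studied since the 1960's (see \cite{KM,Ka,GM}).

\begin{dichotomy}
Every set of integers is either a Sidon set or a set of analyticity.
\end{dichotomy}

Let $\Gamma$ be a discrete abelian group with dual group $G$, and let $E\subset\Gamma$. The {\bf restriction algebra} $A(E)$ consists of the restrictions to $E$ of Fourier transforms of functions in $L^1(G)$, with the quotient norm. We call $E$ a {\bf Sidon set} if $A(E)=c_0(E)$. A function $F:(-1,1)\to\C$ {\bf operates} on $A(E)$ if $F\circ a\in A(E)$ whenever $a\in A(E)$ takes its values in $(-1,1)$. We call $E$ a {\bf set of analyticity} if every such $F$ is given by a convergent power series near $0$. On a Sidon set, every continuous $F$ with $F(0)=0$ operates. So the conjecture says that nothing lies between these two extremes.

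Earlier positive results use extra structure in $E$. Kahane and Katznelson \cite{KK} gave arithmetic conditions for analyticity, and the tensor algebra method of Varopoulos \cite{V} handles sets which contain arbitrarily large sumsets. Katznelson and Malliavin \cite{KM} verified the conjecture for a class of random sets; see also \cite{KK2}. The closest deterministic result we know is Bourgain's proof \cite{B} of the analogous dichotomy for tensor algebras over a product of two discrete sets. We know of no earlier proof for arbitrary sets of integers.

To state our result, put
$$
N_E(t)=\sup\big\{\|e^{ia}\|_{A(B)}:\ B\subset E \text{ finite},\ a:B\to\R,\ \|a\|_{A(B)}\le t\big\}.
$$
We say that $E$ has {\bf exponential growth} if there is a $c>0$ so that $N_E(t)\ge e^{ct}$ for all large $t$.

\begin{theorem}\label{main}
Let $E$ be a subset of a torsion-free discrete abelian group. The following are equivalent:
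\begin{enumerate}
\item $E$ is not a Sidon set.
\item $E$ has exponential growth.
\item $E$ is a set of analyticity.
\end{enumerate}
In particular, the Dichotomy Conjecture is true.
\end{theorem}

Our plan has parallels in the study of the Kadison--Singer problem by Casazza, Fickus, Tremain and Weber \cite{CFTW}. They view an arbitrary contraction as a piece of a very special operator on a larger space, and then turn the problem into one about partitions of the index set. They also use the Rado--Horn ratio, cardinality over dimension, to decide when a partition exists. We use the following two principles, which loosely resemble theirs. The solution of the Kadison--Singer problem itself is not needed.
\vskip8pt
\noindent{\bf Dilation Principle} [Proposition \ref{dilation}]: A smooth strict contraction on a torus is a piece of a unitary exponential on a larger torus. So exponential growth can be tested on products of contractions, and in particular on smoothed partitions.
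\vskip8pt
\noindent{\bf Partition Principle} [Theorem \ref{inverse}]: Partition the group in two by a random character. It is exponentially unlikely that two nearly independent sequences are cut into parts with equal sums, unless they largely agree, up to signs, modulo a set of small dimension.
\vskip8pt

Section 2 reduces Theorem \ref{main} to a lower bound for the norms of products. Section 3 develops the additive form of the Rado--Horn ratio. In Section 4 we treat sets which contain many large clusters. Section 5 proves the Partition Principle, and in Section 6 we apply it to all the remaining sets. Section 7 concerns compact sets and the cases we leave open.
\vskip8pt
\noindent{\bf Notation}: From now on $\Gamma$ is torsion-free, $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. The group $G=\operatorname{Hom}(\Gamma,\T)$ carries its Haar probability measure, and we write $\theta v$ for $\theta(v)$. If $v\ne0$, then $\theta v$ is uniformly distributed on $\T$. For $\theta\in G^k$ we have $\theta v\in\T^k$. Logarithms are natural, and $h$ is the binary entropy function.

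Each finite $B\subset E$ has a {\bf local unit}: a real, finitely supported $u$ with $u=1$ on $B$ and $\|u\|_{A(E)}\le2$ (see \cite[2.6.8]{R}). The functions $v\mapsto e(\theta v)$ have norm one in $A(B)$, and
\begin{equation}\label{dual}
\Big|\sum_{v\in B}c_v\,a(v)\Big|\le\|a\|_{A(B)}\ \sup_{\lambda\in G}\Big|\sum_{v\in B}c_v\,e(\lambda v)\Big|
\end{equation}
for all scalars $c_v$.

\section{Dichotomy in Banach algebras}

The first two results are the classical argument of \cite{HKKR}. We include the proofs in the form we need.

\begin{lemma}\label{hump}
Let $E$ be infinite and let $F$ operate on $A(E)$. There are a finite set $H$ and constants $\delta,C>0$ so that $\|F\circ b\|_{A(B)}\le C$ whenever $B\subset E\setminus H$ is finite, $b$ is real and $\|b\|_{A(B)}<\delta$.
\end{lemma}

{\it Proof}: Since $A(E)\subset c_0(E)$, we have $F(0)=0$. We claim that there are a finite $H_0\subset E$ and $\delta_0,C>0$ so that $\|F\circ a\|_{A(E)}\le C$ for all real, finitely supported $a$ which vanish on $H_0$ and have $\|a\|_{A(E)}<\delta_0$.

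If not, choose inductively real, finitely supported $a_n$ and local units $u_n$ for their supports, so that $a_n$ vanishes on the supports of $u_1,\dots,u_{n-1}$ and
$$
\|a_n\|<2^{-n-1},\qquad \|F\circ a_n\|>n+2\sum_{m<n}\|F\circ a_m\|.
$$
For $a=\sum a_n$ we have $u_n\cdot(F\circ a)=F\circ a_n+u_n\sum_{m<n}F\circ a_m$. Hence $2\|F\circ a\|>n$ for all $n$, a contradiction.

Let $u$ be a local unit for $H_0$, and put $H=\supp u$ and $\delta=\delta_0/6$. Given $b$, extend it to a real element of $A(E)$ of norm less than $\delta$. Multiply the extension by $1-u$ and by a local unit for $B$. The result equals $b$ on $B$, and the claim applies to it.
\qed

\begin{lemma}\label{analytic}
Let $E$ have exponential growth, and let $F$ be defined on $(-\delta,\delta)$. Suppose $\|F\circ b\|_{A(B)}\le C$ whenever $B\subset E$ is finite, $b$ is real and $\|b\|_{A(B)}<\delta$. Then $F$ is analytic at $0$.
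\end{lemma}

{\it Proof}: First, $F$ is continuous. Otherwise there are $x_n\to x\in(-\delta,\delta)$ with $|F(x_n)-F(x)|\ge\rho>0$. Given $T\subset B$, apply the hypothesis to the constant $x$ and to $x+(x_n-x)1_T$ with $n$ large. This gives $\|1_T\|_{A(B)}\le 2C/\rho$. Every function from $B$ to $[0,1]$ is a convex combination of indicators, so $N_E\le8C/\rho$, a contradiction.

Put $r=\delta/3$ and $g(s)=F(r\sin s)$, and let $g_m$ be the Fourier coefficients of $g$. If $a$ is real and $\|a\|_{A(B)}\le1$, then $\|r\sin(a+s)\|_{A(B)}\le re<\delta$ for all real $s$. Also,
$$
g_m\,e^{ima}=\frac1{2\pi}\int_0^{2\pi}g(a+s)e^{-ims}\,ds .
$$
Hence $|g_m|N_E(|m|)\le C$. So $g_m$ decays exponentially, $g$ is real analytic, and $F(x)=g(\arcsin(x/r))$ is analytic at $0$.
\qed

Next we prove the Dilation Principle. The M\"obius average in the proof is the one used by Harris \cite{H} for the Russo--Dye theorem.

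\begin{proposition}\label{dilation}
Let $\Psi:\T^j\to\C$ be smooth with $|\Psi|\le1$, and let $c,c_1>0$. Suppose that for each $k\ge1$ there are a finite $B\subset E$ and $\theta_1,\dots,\theta_k\in G^j$ so that $\Phi(v)=\prod_{l=1}^k\Psi(\theta_lv)$ satisfies $\|\Phi\|_{A(B)}\ge c_1e^{ck}$. Then $E$ has exponential growth.
\end{proposition}

{\it Proof}: Let $\rho=e^{-c/2}$. For $|w|=1$ put $f_w=2\arg(1+\rho\bar w\Psi)$, using the principal branch. These real functions are uniformly smooth, so $\sum_m|\widehat{f_w}(m)|\le C$ for all $w$. The mean value property gives
$$
\rho\Psi=\int\frac{\rho\Psi+w}{1+\rho\overline\Psi w}\,dw=\int w\,e^{if_w}\,dw,
$$
where $dw$ is normalized arc length. So $\rho^k\Phi$ is an average of unimodular multiples of functions $e^{ia}$, where $a(v)=\sum_lf_{w_l}(\theta_lv)$ is real and $\|a\|_{A(B)}\le Ck$. Hence $N_E(Ck)\ge c_1e^{ck/2}$. Since $N_E$ is nondecreasing, the result follows.
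\qed

\section{Additive dimension: the working language}

For a sequence $R=(v_1,\dots,v_p)$ in $\Gamma$ and $m\in\Z^p$, write $m\cdot R=\sum m_iv_i$. A {\bf $K$-relation} of $R$ is an $m$ with $\|m\|_\infty\le K$ and $m\cdot R=0$. Let $r_K(R)$ be the number of $K$-relations, including $m=0$, and put
$$
Z_K(R)=\sum_{K\text{-relations }m}2^{-|\supp m|}\le r_K(R).
$$
Neither quantity increases when we pass to a subsequence. We call $R$ {\bf $K$-independent} if $r_K(R)=1$. The {\bf dimension} $\dim V$ of $V\subset\Gamma$ is the largest length of a $1$-independent sequence in $V$.

Dimension is subadditive under unions, and $|V|\le3^{\dim V}$. Since $\Gamma$ is torsion-free, multiplying all elements of a set by a nonzero integer does not change its dimension. By a theorem of Pisier \cite{P}, the Rado--Horn ratio for this dimension detects Sidon sets.

\begin{theorem}[Pisier]\label{pisier}
A set $E\subset\Gamma\setminus\{0\}$ is a Sidon set if and only if $|V|/\dim V$ is bounded over the nonempty finite sets $V\subset E$.
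\end{theorem}

The next two lemmas are known. The first is a form of Chang's lemma \cite{C}, and the second is the random selection used in the proof of Pisier's theorem.

\begin{lemma}\label{chang}
Let $\beta$ be a probability measure on $G$ with density at most $e^s$, and let $0<\delta\le1$. Then $\dim\{v:|\widehat\beta(v)|\ge\delta\}\le4s/\delta^2$.
\end{lemma}

{\it Proof}: Let $v_1,\dots,v_q$ be $1$-independent and lie in this set. Choose phases so that $c_i(\theta)=\cos(2\pi\theta v_i-\phi_i)$ satisfies $\int c_i\,d\beta\ge\delta$. The product $Q=\prod(1+\frac\delta2c_i)$ has Haar integral $1$. Since $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$,
$$
s\ge\log\int Q\,d\beta\ge\int\log Q\,d\beta\ge q\delta^2/4 .
$$
\qed

\begin{lemma}\label{extract}
There is an absolute constant $s_0$ so that every sequence $R$ of length $s\ge s_0$ with $Z_K(R)\le2^{s/16}$ has a $K$-independent subsequence of length at least $s/10$.
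\end{lemma}

{\it Proof}: Keep each index independently with probability $1/4$. The expected number of $K$-relations which are supported on the kept indices and have support of size at least $s/8$ is at most $2^{-s/8}Z_K(R)\le2^{-s/16}$. So for large $s$, some outcome keeps at least $9s/40$ indices and has no such relation. Take a $K$-relation on the kept indices with largest support, and delete that support. The rest is $K$-independent, since a nonzero relation on it could be added to the one we chose.
\qed

We now show that a set of small dimension has few sums. The extremal choice in the proof is modeled on Petridis \cite{Pe}.

\begin{proposition}\label{sums}
For each $\eta>0$ there is a $C(\eta)\ge1$ with the following property. Let $v_1,\dots,v_N$ lie in a set of dimension $n$, and let $1\le p\le N$. Then the sums of at most $p$ of the $v_i$, with repetitions allowed, take at most $C(\eta)^n(2N/p)^{\eta p}$ values.
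\end{proposition}

{\it Proof}: We may assume $n\ge1$. Consider finite sequences $U$ with entries among the $v_i$, repetitions allowed. By Lemma \ref{extract}, those with $Z_1(U)2^{-|U|/16}\le1$ have $|U|\le\max(s_0,10n)$. The empty sequence is one of them. So some $U$ minimizes $Z_1(U)2^{-|U|/16}$, and $|U|\le\max(s_0,10n)$. Let $\beta$ be the probability measure with density
$$
Z_1(U)^{-1}\prod_{u\in U}(1+\cos2\pi\theta u).
$$
Its transform vanishes off $\{m\cdot U:\|m\|_\infty\le1\}$.

Let $R$ be another such sequence, of length $s\ge1$. Comparing $U$ with the concatenation $(U,R)$ gives
$$
\sum_{y\in\{-1,0,1\}^s}2^{-|\supp y|}\,\widehat\beta(y\cdot R)=\frac{Z_1(U,R)}{Z_1(U)}\ge2^{s/16}.
$$
The terms with $|\supp y|<s/200$ contribute at most $e^{h(1/200)s}<2^{s/16}$. So there are $y$ with $|\supp y|\ge s/200$ and $m$ with $\|m\|_\infty\le1$ such that $y\cdot R=m\cdot U$. Changing both signs if necessary, at least $s/400$ coordinates of $y$ equal $1$. With ${\bf1}=(1,\dots,1)$, we have
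$$
{\bf1}\cdot R=m\cdot U+({\bf1}-y)\cdot R=m\cdot U+{\bf1}\cdot R_1+2({\bf1}\cdot R_2),
$$
where $R_1,R_2$ are subsequences of $R$ of total length at most $(399/400)s$.

Apply the same step to $R_1$ and $R_2$, and continue for $t$ rounds in all. Put $\xi=(399/400)^t$. Each sum we are counting is then $m\cdot U$, with $\|m\|_\infty\le(3^t-1)/2$, plus at most $\xi p$ terms of the form $2^lv_i$ with $0\le l\le t$. The number of such expressions is at most
$$
3^{t|U|}\binom{N(t+1)+\lfloor\xi p\rfloor}{\lfloor\xi p\rfloor}\le3^{t|U|}\Big(\frac{e(t+2)}{\xi}\cdot\frac Np\Big)^{\xi p}.
$$
Choose $t$ so that $\xi\le\eta$ and $(e(t+2)/\xi)^\xi\le2^\eta$.
\qed

The following consequence is close to the entropy conditions of \cite{P}.

\begin{corollary}\label{net}
Let $\nu$ be a probability measure on a finite set $\Delta\subset\Gamma$, and let $\tau>0$. For the pseudometric $\rho(\lambda,\lambda')=\int|e(\lambda d)-e(\lambda'd)|\,d\nu(d)$, the group $G$ has a $\tau$-net with at most $2\exp(C_\tau\dim\Delta)$ points. Here $C_\tau$ depends only on $\tau$.
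\end{corollary}

{\it Proof}: Put $\delta=\tau^2/32$ and start with $W=\{0\}$. As long as some $d\in\Delta$ has $|W\cup(W+d)|>(1+\delta)|W|$, replace $W$ by $W\cup(W+d)$. After $u$ steps, Proposition \ref{sums} with $p=N=u$ gives
$$
(1+\delta)^u\le|W|\le C(\eta)^{\dim\Delta}\,2^{\eta u}.
$$
Taking $2^\eta=\sqrt{1+\delta}$, we see that the process stops, with $|W|\le\exp(C_\tau\dim\Delta)$.

Let $\beta$ be the probability measure with density $|W|^{-1}|\sum_{w\in W}e(\lambda w)|^2\le|W|$. For $d\in\Delta$ we have $\widehat\beta(d)=|W\cap(W+d)|/|W|\ge1-\delta$. Hence $\int\rho(\lambda,0)\,d\beta\le\sqrt{2\delta}=\tau/4$. So the closed ball of radius $\tau/2$ about $0$ has $\beta$-measure at least $1/2$, and Haar measure at least $1/(2|W|)$. A maximal set with mutual distances greater than $\tau$ is the required net.
\qed

\section{Dichotomy for clustered sets}

The following definition describes a weak substitute for the sumsets of \cite{V}.

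\begin{definition}
Let $L\ge2$ be an integer. A set $E\subset\Gamma$ is {\bf $L$-clustered} if there are a $256$-independent sequence $(u_1,\dots,u_m)$ in $\Gamma$, $m\ge1$, and a set $\Delta\subset\Gamma$ so that
$$
\dim\Delta\le m/L\qquad\text{and}\qquad|E\cap(u_i+\Delta)|\ge L\quad\text{for all }i.
$$
\end{definition}

Note that $\dim\Delta\ge1$ here, and so $m\ge L$.

\begin{theorem}\label{clustered}
If $E\subset\Gamma\setminus\{0\}$ is $L$-clustered for every $L$, then $E$ has exponential growth.
\end{theorem}

{\it Proof}: Let $\Psi(x)=512^{-1/2}\sum_{l=0}^{255}\pm e(lx)$ be the normalized Rudin--Shapiro polynomial (see \cite{Ka}). Then $|\Psi|\le1$ and $\int|\Psi|^2=1/2$. Fix $k$ and put $\alpha=16^{-k}$. On $\T^k$ let
$$
\Phi(x)=\prod_{l=1}^k\Psi(x_l),\qquad \kappa(z)=\int\Phi(x+z)\overline{\Phi(x)}\,dx .
$$
By Parseval's identity, $\|\kappa\|_1\le\|\kappa\|_2=32^{-k}$.

Let $L\ge32^k$ be large, and take $u_i$ and $\Delta$ from the definition. Choose $\Delta_i\subset\Delta$ with $|\Delta_i|=L$ and $u_i+\Delta_i\subset E$. Put $B=\bigcup_i(u_i+\Delta_i)$. For $\theta\in G^k$, $\lambda\in G$ and $x\in\T^k$ let
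$$
f_i^{\theta,\lambda}(x)=\Big|\frac1L\sum_{d\in\Delta_i}\overline{\Phi(x+\theta d)}\,e(\lambda d)\Big|^2 .
$$
This is a trigonometric polynomial with values in $[0,1]$, of degree at most $255$ in each variable. We choose $\theta$ at random and impose three conditions.
\vskip6pt
\noindent{\bf Step 1}: The random variable
$$
a(\theta)=\frac1{mL}\sum_i\sum_{d\in\Delta_i}|\Phi(\theta(u_i+d))|^2
$$
lies in $[0,1]$ and has mean $2^{-k}$. So $a(\theta)\ge2^{-k-1}$ with probability at least $2^{-k-1}$.
\vskip6pt
\noindent{\bf Step 2}: For every $\lambda$,
$$
\frac1m\sum_i\int f_i^{\theta,\lambda}\le b(\theta):=\frac1{mL^2}\sum_i\sum_{d,d'\in\Delta_i}|\kappa(\theta(d-d'))|.
$$
We have $\EE b\le32^{-k}+1/L\le2\cdot32^{-k}$. So $b(\theta)\le8\alpha$ outside an event of probability at most $2^{-k-2}$.
\vskip6pt
\noindent{\bf Step 3}: Let $\mathcal N$ be the $\tau$-net of Corollary \ref{net} for the average of the uniform measures on the $\Delta_i$. Since $\Psi$ is Lipschitz, we can choose $\tau$, depending only on $k$, so that each $(\theta,\lambda)$ has a $(\theta',\lambda')\in\mathcal N^{k+1}$ with
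\begin{equation}\label{approx}
\frac1m\sum_i\|f_i^{\theta,\lambda}-f_i^{\theta',\lambda'}\|_\infty\le\alpha .
\end{equation}
Fix $(\theta',\lambda')\in\mathcal N^{k+1}$ and write $f_i=f_i^{\theta',\lambda'}$. Using $2^y\le1+y\le4^y$ on $[0,1]$ and the $256$-independence of the $u_i$,
$$
\EE\,2^{\sum_if_i(\theta u_i)}\le\EE\prod_i\big(1+f_i(\theta u_i)\big)=\prod_i\Big(1+\int f_i\Big)\le4^{\sum_i\int f_i}.
$$
Hence
\begin{equation}\label{tail}
\frac1m\sum_if_i(\theta u_i)\le\frac2m\sum_i\int f_i+\alpha
\end{equation}
holds for all points of $\mathcal N^{k+1}$, outside an event of probability at most $(2e^{C_\tau m/L})^{k+1}2^{-\alpha m}$. Since $m\ge L$, this is less than $2^{-k-2}$ when $L$ is large.
\vskip6pt
Fix a $\theta$ satisfying all three conditions. By \eqref{approx} and \eqref{tail}, for every $\lambda\in G$,
\begin{align*}
\Big|\frac1{mL}\sum_i\sum_{d\in\Delta_i}\overline{\Phi(\theta(u_i+d))}\,e(\lambda(u_i+d))\Big|^2
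&\le\frac1m\sum_if_i^{\theta,\lambda}(\theta u_i)\\
&\le2b(\theta)+4\alpha\le20\alpha .
\end{align*}
By \eqref{dual}, the function $v\mapsto\Phi(\theta v)$ has norm at least $a(\theta)/\sqrt{20\alpha}\ge2^k/9$ in $A(B)$. Now apply Proposition \ref{dilation}.
\qed

\section{Dichotomy and the discrete cube}

Each $\theta\in G$ partitions $\Gamma$ according to whether $\theta v\in[0,\frac12)$. For $R=(v_1,\dots,v_p)$, let $X_R(\theta)\in\{0,1\}^p$ have coordinates $1_{[0,1/2)}(\theta v_i)$. For two sequences of length $p$, put
$$
\omega(R,R')=\PP\big\{\theta:\ X_R(\theta)\cdot R=X_{R'}(\theta)\cdot R'\big\}.
$$
The main theorem of this section is the Partition Principle.

\begin{theorem}\label{inverse}
For every $\eta>0$ there are $0<\epsilon\le1/400$, $K\ge256$ and $p_0$ so that the following holds for $p\ge p_0$. Let $R=(v_i)$ and $R'=(v_j')$ have length $p$, and assume
$$
r_K(R)\le e^{\epsilon p},\qquad r_K(R')\le e^{\epsilon p},\qquad\omega(R,R')\ge e^{-\epsilon p}.
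$$
Then there are a permutation $\sigma$ and a set $\Delta$ with $\dim\Delta\le\eta p$ so that $v_j'\in\pm v_{\sigma(j)}+\Delta$ for at least $p/2$ indices $j$.
\end{theorem}

We first prove a rigidity result for almost additive maps of the cube $\{0,1\}^p\subset\Z^p$. In this section $|\cdot|$ denotes the $\ell_1$-norm of a vector. We use the following theorem \cite{FKN}, in which $\widehat g(I)$ are the Walsh coefficients.

\begin{theorem}[Friedgut--Kalai--Naor]\label{fkn}
There is an absolute constant $C$ so that for each $g:\{0,1\}^p\to\{\pm1\}$, one of the functions $g_0=\pm1$ or $g_0=\pm(-1)^{x_i}$ satisfies $\PP(g\ne g_0)\le C\sum_{|I|\ge2}\widehat g(I)^2$.
\end{theorem}

\begin{proposition}\label{cube}
For every $\eta>0$ there are $\epsilon>0$ and $p_0$ so that the following holds for $p\ge p_0$. Let $\cB\subset\{0,1\}^p$ have at least $2^pe^{-\epsilon p}$ points, and let $M:\cB\to\{0,1\}^p$ be injective. Assume that for each $d\in\Z^p$, the set
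$$
\{Mx-Mx':\ x,x'\in\cB,\ x-x'=d\}
$$
has at most $e^{\epsilon p}$ elements. Then there are a permutation $\sigma$ and bits $c_j$ so that the map $Sx=(x_{\sigma(j)}\oplus c_j)_j$ satisfies $|Mx-Sx|\le\eta p$ for at least $2^pe^{-\eta p}$ points $x\in\cB$.
\end{proposition}

{\it Proof}: The notation $o(\cdot)$ refers to the limit $p\to\infty$ followed by $\epsilon\to0$, uniformly in $\cB$ and $M$. Let $X$ be uniform on the cube. Obtain $X'$ by flipping each bit of $X$ independently with probability $1/4$. Let $Tx$ be a point of $\cB$ nearest to $x$, and put $f=M\circ T$.

The bounded differences inequality, applied to the distance from $\cB$, gives $\EE|X-TX|\le p\sqrt{\epsilon/2}$. With $r=p\sqrt\epsilon$, it also gives $\PP(|X-TX|>r)=o(1)$. Let $b\le e^{h(\sqrt\epsilon)p}$ be the size of a ball of radius $r$.
\vskip6pt
\noindent{\bf Step 1}: $\EE|f(X)-f(X')|\le p/4+o(p)$.

Put $\zeta=\epsilon^{1/4}$. Call $(x,x')\in\cB^2$ {\it expanding} if $|Mx-Mx'|>|x-x'|+\zeta p$. The equation $Mx-Mx'=d'$ determines $Mx$ on the support of $d'$. Since $M$ is injective, it has at most $2^{p-|d'|}$ solutions. So at most $e^{\epsilon p}2^{p-|d|-\zeta p}$ expanding pairs have difference $d$. Given $X-X'=d$, the pair $(X,X')$ is uniform on $2^{p-|d|}$ pairs. Hence it is expanding with probability at most $e^{\epsilon p}2^{-\zeta p}$.

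Changing one bit of a pair changes its probability by a factor of at most $3$. So $(TX,TX')$ is expanding with probability at most
$$
2\,\PP(|X-TX|>r)+b^2\,3^{2r}e^{\epsilon p}2^{-\zeta p}=o(1).
$$
Since $\EE|TX-TX'|\le p/4+o(p)$, Step 1 follows.
\vskip6pt
\noindent{\bf Step 2}: There are a map $\sigma$ of $\{1,\dots,p\}$ to itself and bits $c_j$ so that $\EE|f(X)-SX|=o(p)$.

The map $f$ is at most $b$-to-one on $\{x:|x-Tx|\le r\}$. So its Shannon entropy satisfies
\begin{equation}\label{entropy}
\mathcal H(f(X))\ge p\log2-o(p).
\end{equation}
Put $g_j=(-1)^{f_j}$, $a_j=\widehat{g_j}(\emptyset)^2$ and $w_j=\sum_{|I|\ge2}\widehat{g_j}(I)^2$. Subadditivity of entropy and Pinsker's inequality give $\sum a_j=o(p)$. Also,
$$
\PP\big(f_j(X)\ne f_j(X')\big)=\frac12-\frac12\sum_I2^{-|I|}\widehat{g_j}(I)^2\ge\frac14-\frac{a_j}4+\frac{w_j}8 .
$$
By Step 1, $\sum w_j=o(p)$. Apply Theorem \ref{fkn} to each $g_j$. If the approximating function is constant, then $Cw_j>1/4$ or $a_j\ge1/4$. This happens for only $o(p)$ indices, and for these we choose $\sigma(j)$ and $c_j$ arbitrarily. Step 2 follows.
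\vskip6pt
\noindent{\bf Step 3}: Completion of the proof.

By Step 2, $\mathcal H(f(X))\le\mathcal H(SX)+o(p)$. So by \eqref{entropy}, the range of $\sigma$ has $p-o(p)$ elements. After changing $\sigma$ at $o(p)$ places, we may assume it is a permutation. Then $S$ is an isometry, and $\EE|M(TX)-S(TX)|=o(p)$. For small $\epsilon$ and large $p$, at least half of all $x$ therefore satisfy both $|x-Tx|\le r$ and $|M(Tx)-S(Tx)|\le\eta p$. These give at least $2^{p-1}/b\ge2^pe^{-\eta p}$ distinct points $Tx$.
\qed
\vskip6pt
\noindent{\bf Proof of Theorem \ref{inverse}}: We may assume $\eta<1/80$. Put $\eta_1=\eta/4000$. Choose $\epsilon\le\eta_1/3$ so that Proposition \ref{cube} holds with $\eta_1$ and $6\epsilon$ in place of $\eta$ and $\epsilon$. Choose a trigonometric polynomial $w\ge1_{[0,1/2]}$ with $\int w\le e^\epsilon/2$, and let $K\ge256$ bound its degree. Throughout, $p$ is large.

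Write $X=X_R$ and $Y=X_{R'}$. Each of the two half circles has its indicator bounded by a translate of $w$, and $|\widehat w|\le\int w$. Expanding the product of these translates gives
\begin{equation}\label{atom}
\PP(X=x)\le r_K(R)\Big(\int w\Big)^p\le2^{-p}e^{2\epsilon p}\qquad\text{for all }x .
\end{equation}

Consider the pairs $(x,y)$ of points of the cube with $x\cdot R=y\cdot R'$. Each $x$, and each $y$, belongs to at most $e^{\epsilon p}$ of them. Call such a pair {\it heavy} if $\PP(X=x,Y=y)\ge2^{-p}e^{-3\epsilon p}$. The other pairs have total probability at most $e^{-2\epsilon p}$. So the heavy pairs have total probability at least $e^{-\epsilon p}-e^{-2\epsilon p}\ge e^{-2\epsilon p}$. By \eqref{atom} there are at least $2^pe^{-4\epsilon p}$ of them.

A greedy choice gives a matching of at least $2^pe^{-6\epsilon p}$ heavy pairs. We view it as the graph of an injection $M:\cB\to\{0,1\}^p$. If $x-x'=d$, then $d'=Mx-Mx'$ satisfies $d'\cdot R'=d\cdot R$. So for fixed $d$ there are at most $r_2(R')\le e^{\epsilon p}$ possible values of $d'$. Hence Proposition \ref{cube} applies and gives $S$, $\sigma$ and $c_j$. Since our pairs are heavy, the set
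$$
\Omega=\{\theta:\ |Y(\theta)-SX(\theta)|\le\eta_1p\}
$$
has Haar measure at least $e^{-(\eta_1+3\epsilon)p}\ge e^{-2\eta_1p}$. Let $\beta$ be normalized Haar measure on $\Omega$, and put
$$
\Delta=\{v:\ |\widehat\beta(v)|\ge1/14\ \text{ or }\ |\widehat\beta(2v)|\ge1/14\}.
$$
By Lemma \ref{chang}, $\dim\Delta\le2\cdot4\cdot14^2\cdot2\eta_1p\le\eta p$.

For all but at most $16\eta_1p$ indices $j$, the event $Y_j=X_{\sigma(j)}\oplus c_j$ has $\beta$-measure at least $15/16$. Fix such a $j$, and put
$$
a=2\pi(-1)^{c_j}\theta v_{\sigma(j)},\qquad b=2\pi\theta v_j',\qquad z=\sin a\sin b .
$$
On this event $0\le z\le1$, and $z-z^2\ge-2$ everywhere. So $\int(z-z^2)\,d\beta\ge-1/8$. On the other hand,
\begin{align*}
z-z^2=-\frac14&+\frac{\cos(a-b)-\cos(a+b)}2+\frac{\cos2a+\cos2b}4\\
&-\frac{\cos(2a-2b)+\cos(2a+2b)}8 .
\end{align*}
The coefficients of the cosines have absolute sum $7/4$. So one of the cosines has an integral of modulus at least $1/14$. This means that one of the four elements $v_j'\pm v_{\sigma(j)}$, $v_{\sigma(j)}$, $v_j'$ lies in $\Delta$.

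Finally, fewer than $p/8$ entries of $R$ lie in $\Delta$. Otherwise Lemma \ref{extract} would apply to these entries and give $\dim\Delta\ge p/80$. The same holds for $R'$. This leaves at least $p-16\eta_1p-p/4\ge p/2$ indices $j$ as required.
\qed

\section{Dichotomy for sets without clusters}

We now treat the sets not covered by Theorem \ref{clustered}. We estimate the supremum of a trigonometric polynomial by adding up the coefficients of a high power of it. Proposition \ref{sums} shows that this power has few frequencies, and Theorem \ref{inverse} produces cancellation at each frequency.

\begin{theorem}\label{unclustered}
If $E\subset\Gamma\setminus\{0\}$ is not a Sidon set, and $E$ fails to be $L$-clustered for some $L$, then $E$ has exponential growth.
\end{theorem}

{\it Proof}: Let $\epsilon$, $K$ and $p_0$ be given by Theorem \ref{inverse} for $\eta=1/(2560L^2)$. Choose smooth functions $0\le w_1\le1_{[0,1/2)}$ and $0\le w_0\le1_{[1/2,1)}$ on $\T$ so that $w=w_0+w_1$ has $\int w\ge e^{-\epsilon/4}$. On $\T^2$ put
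$$
\Psi(x,y)=w_0(x)+w_1(x)e(y),\qquad\Psi^\#(x,y)=1_{[1/2,1)}(x)+1_{[0,1/2)}(x)e(y).
$$
Then $\Psi$ is smooth, $|\Psi|\le1$ and $\Psi\overline{\Psi^\#}=w(x)$. These choices depend only on $L$.

Fix $k$. We will choose $0<\gamma<1$ depending on $L$ and $k$, and then a large $D_0$ depending on $L$, $k$ and $\gamma$. By Theorem \ref{pisier}, some finite subset of $E$ has Rado--Horn ratio at least $D_0$. Among its nonempty subsets, let $V$ have the largest ratio $D\ge D_0$, and put $n=\dim V$. Then
\begin{equation}\label{balanced}
|V|=Dn\qquad\text{and}\qquad|W|\le D\dim W\quad\text{for all }W\subset V .
\end{equation}
Put $p=\lfloor\gamma n\rfloor$. Since $Dn\le3^n$, we may assume that $p$ is as large as we wish and that $n\le2p/\gamma$.

Let $R=(v_1,\dots,v_p)$ and $R'$ be independent and uniform in $V^p$. Call a sequence in $V^p$ {\it good} if it has at most $e^{\epsilon p}$ $K$-relations. Call two good sequences {\it linked} if $\omega(R,R')\ge e^{-\epsilon p}$.
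\vskip6pt
\noindent{\bf Step 1}: If $\gamma$ is small enough, then $\PP(R\text{ is not good})\le e^{-\epsilon kp/2}$.

{\it Proof of Step 1}: Choose an integer $J$ with $1-K/J\ge e^{-\epsilon/2}$. Let
$$
Q(x)=\sum_{|l|<J}(1-|l|/J)\,e(lx)
$$
be the Fej\'er kernel, so that $0\le Q\le J$. Put $z_i=\int\prod_{j\le i}Q(\theta v_j)\,d\theta$. Expanding the product shows that
$$
z_i\ge1\qquad\text{and}\qquad z_p\ge e^{-\epsilon p/2}\,r_K(R).
$$
Let $\beta_i$ have density $z_i^{-1}\prod_{j\le i}Q(\theta v_j)\le J^p$. Then $z_{i+1}/z_i=\int Q(\theta v_{i+1})\,d\beta_i\le J$.

Put $\delta=\epsilon/(8J)$. Call the index $i+1$ {\it bad} if $|\widehat{\beta_i}(lv_{i+1})|\ge\delta$ for some $1\le l<J$. If it is not bad, then $z_{i+1}/z_i\le1+2J\delta\le e^{\epsilon/4}$. For each $l$, Lemma \ref{chang} shows that $\{v\in V:|\widehat{\beta_i}(lv)|\ge\delta\}$ has dimension at most $4\delta^{-2}p\log J$. So by \eqref{balanced}, given $v_1,\dots,v_i$, the index $i+1$ is bad with probability at most $C_1\gamma$, where $C_1=4J\delta^{-2}\log J$.

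Put $\epsilon_1=\epsilon/(4\log J)$. If fewer than $\epsilon_1p$ indices are bad, then $z_p\le e^{\epsilon p/2}$ and $R$ is good. When $C_1\gamma\le1$, the opposite event has probability at most $2^p(C_1\gamma)^{\epsilon_1p}$. We fix $\gamma$ so that $2(C_1\gamma)^{\epsilon_1}\le e^{-\epsilon k/2}$.
\vskip6pt
\noindent{\bf Step 2}: For each good $R$ there is a set $H\subset V$ with $|H|\le16Lp$ so that every sequence linked to $R$ has at least $p/4$ entries in $H$.

{\it Proof of Step 2}: Suppose not, and put $q=16L$. Then we can choose $R^1,\dots,R^q$ linked to $R$, so that fewer than $p/4$ entries of each $R^t$ occur in $R^1,\dots,R^{t-1}$. Call the other entries of $R^t$ {\it new}. Apply Theorem \ref{inverse} to each pair $(R,R^t)$, and let $\Delta$ be the union of the resulting sets. Then
$$
\dim\Delta\le q\eta p=\frac p{160L}.
$$

For each $t$ there are at least $p/4$ indices $i$ for which $v_i+\Delta$ or $-v_i+\Delta$ contains a new entry of $R^t$. So for one sign $s$, there are at least $qp/8$ pairs $(t,i)$ for which $sv_i+\Delta$ contains a new entry of $R^t$. Each $i$ occurs in at most $q$ of these pairs. Hence at least $p/16$ indices $i$ occur in at least $q/16=L$ of them. New entries belonging to different $t$ are distinct, so these indices satisfy $|E\cap(sv_i+\Delta)|\ge L$.

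Since $R$ is good, $K\ge256$ and $e^{\epsilon p}\le2^{p/256}$, Lemma \ref{extract} gives a $256$-independent subsequence of these $sv_i$ of length $m\ge p/160$. Then $\dim\Delta\le m/L$. So $E$ is $L$-clustered, a contradiction.
\vskip6pt
\noindent{\bf Step 3}: Let $\theta_1,\dots,\theta_k$ be independent and uniform in $G^2$, and put
$$
\Phi^\#(v)=\prod_{l=1}^k\Psi^\#(\theta_lv),\qquad P(\lambda)=\frac1{|V|}\sum_{v\in V}\overline{\Phi^\#(v)}\,e(\lambda v).
$$
If $D_0$ is large enough, then $\EE\|P\|_\infty^p\le3e^{-\epsilon kp/2}$.

{\it Proof of Step 3}: Write $\Phi^\#(R)=\prod_i\Phi^\#(v_i)$. For $(\theta,\theta')\in G^2$ we have
$$
\prod_i\Psi^\#(\theta v_i,\theta'v_i)=e\big(\theta'(X_R(\theta)\cdot R)\big).
$$
Integrating first in $\theta'$ and then in $\theta$, we obtain for fixed $R$ and $R'$
\begin{equation}\label{overlap}
\EE\ \overline{\Phi^\#(R)}\,\Phi^\#(R')=\omega(R,R')^k .
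\end{equation}
Let $\Sigma$ be the set of sums ${\bf1}\cdot R$ with $R\in V^p$. For $u\in\Sigma$ put
$$
\mu_u=\PP({\bf1}\cdot R=u),\qquad c_u=|V|^{-p}\sum_{R\text{ good},\ {\bf1}\cdot R=u}\overline{\Phi^\#(R)} .
$$
Expanding $P^p$ gives
\begin{equation}\label{power}
\|P\|_\infty^p\le\PP(R\text{ is not good})+\sum_{u\in\Sigma}|c_u| .
\end{equation}

Assume $D_0\ge16L$. By Step 2, the probability that $R'$ is linked to a given good $R$ is at most $\kappa=2^p(16Lp/|V|)^{p/4}$. Separating linked from unlinked pairs in \eqref{overlap}, we get
$$
\EE|c_u|^2\le\mu_u^2\,e^{-\epsilon kp}+\mu_u\kappa .
$$
Since $\sum\mu_u=1$, the Cauchy--Schwarz inequality gives
$$
\EE\sum_u|c_u|\le e^{-\epsilon kp/2}+\sqrt{\kappa|\Sigma|}.
$$
By Proposition \ref{sums}, $|\Sigma|\le C_2^n(2|V|/p)^{p/8}$ with an absolute constant $C_2$. As $p/|V|\le1/D$ and $n\le2p/\gamma$,
$$
\kappa|\Sigma|\le\big(5L\,C_2^{2/\gamma}D^{-1/8}\big)^p .
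$$
This is at most $e^{-\epsilon kp}$ when $D_0$ is large. Step 3 now follows from \eqref{power} and Step 1.
\vskip6pt
\noindent{\bf Step 4}: Completion of the proof.

By Step 3, $\|P\|_\infty\le2e^{-\epsilon k/2}$ outside an event of probability at most $3\cdot2^{-p}$. Put $\Phi(v)=\prod_l\Psi(\theta_lv)$. The random variable
$$
\frac1{|V|}\sum_{v\in V}\Phi(v)\overline{\Phi^\#(v)}
$$
lies in $[0,1]$ and has mean $(\int w)^k\ge e^{-\epsilon k/4}$. So it is at least $\frac12e^{-\epsilon k/4}$ with probability at least $\frac12e^{-\epsilon k/4}$. For large $p$ the two estimates hold together for some $\theta_1,\dots,\theta_k$. Then \eqref{dual} gives
$$
\|\Phi\|_{A(V)}\ge\tfrac14e^{\epsilon k/4}.
$$
Since $\Psi$ and $\epsilon$ do not depend on $k$, Proposition \ref{dilation} applies.
\qed
\vskip6pt
\noindent{\bf Proof of Theorem \ref{main}}: If $E$ is a Sidon set, then $N_E$ is bounded and $F(x)=|x|$ operates on $A(E)$. So each of (2) and (3) implies (1).

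$(1)\Rightarrow(2)$: Adding finitely many points to a Sidon set gives a Sidon set. So $E\setminus\{0\}$ is not a Sidon set, and either Theorem \ref{clustered} or Theorem \ref{unclustered} applies to it.

$(1)\Rightarrow(3)$: Let $F$ operate on $A(E)$, and take $H$ from Lemma \ref{hump}. The set $E\setminus H$ is not a Sidon set, so it has exponential growth. By Lemma \ref{analytic}, $F$ is analytic at $0$.
\qed

\section{Towards the dichotomy for compact sets}

There is a parallel conjecture for compact sets $E\subset\R$. Here $A(E)$ is the restriction of $A(\R)=\widehat{L^1(\R)}$, and $E$ is a {\bf Helson set} if $A(E)=C(E)$. Theorem \ref{main} settles the countable case.

\begin{corollary}
Let $E\subset\R$ be compact and countable. If $E$ is not a Helson set, then every function which operates on $A(E)$ is analytic on $(-1,1)$.
\end{corollary}

{\it Proof}: Let $\Gamma$ be $\R$ with the discrete topology. Since $\R$ is dense in the dual of $\Gamma$, the two meanings of the norm of $A(B)$ agree for finite $B$. All measures on $E$ are discrete, so by duality $E$ is not a Sidon subset of $\Gamma$. By Theorem \ref{pisier}, finite unions of Sidon sets are Sidon sets. So by compactness there is an $x_0$ such that
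$$
E_r=\{x\in E:0<|x-x_0|<r\}
$$
is not a Sidon set for any $r>0$. Each $E_r$ has exponential growth by Theorem \ref{main}.

Let $F$ operate, fix $y\in(-1,1)$, and put $F_y(s)=F(y+s)-F(y)$. We claim that for some $r>0$, the norm $\|F_y\circ a\|_{A(E)}$ is bounded over the real $a\in A(\R)$ of small norm with compact support in $\{0<|x-x_0|<3r\}$.

If not, choose inductively such $a_n$, with $\sum\|a_n\|<1-|y|$ and $\|F_y\circ a_n\|_{A(E)}>n$, together with trapezoids $u_n$ of norm at most $3$ which equal $1$ near $x_0$. We can arrange that $u_n=0$ on the supports of $a_1,\dots,a_n$ and $u_n=1$ on all later supports. For $a=\sum a_n$ we have $(1-u_n)(F_y\circ a)=\sum_{m\le n}F_y\circ a_m$. So $\|F_y\circ a_n\|\le8\|F_y\circ a\|$ for all $n$, a contradiction.

Multiplying by trapezoids, each real $b$ on a finite $B\subset E_r$ extends to an $a$ supported as in the claim, with norm at most an absolute constant times $\|b\|_{A(B)}$. So Lemma \ref{analytic} applies to $F_y$ and $E_r$, and $F$ is analytic at $y$.
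\qed

Two forms of the dichotomy problem are not settled here. The first concerns uncountable compact sets, where the failure of the Helson property need not be visible on finite subsets. The second concerns discrete groups with torsion. Our argument uses both that $\theta v$ is uniform on $\T$ and that dilation preserves dimension, and these fail in such groups.

\end{document}
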